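# Interior smoothness of planar neo-Hookean minimizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimizers of $\int \frac12|Du|^2+H(\det Du)$ in the plane, where $H$ is any smooth convex function that blows up at $0$. We prove that every locally injective minimizer is $C^\infty$ in the interior, has positive Jacobian, and solves the Euler–Lagrange system. For homeomorphic boundary data, the inverse of every minimizer is smooth throughout the deformed domain. For incompressible materials we obtain a minimizer that is a smooth area-preserving diffeomorphism. No regularity beyond finite energy is assumed.

## 1. Introduction

Consider the neo-Hookean energy
$$E(u)=\int_\Omega \tfrac12|Du|^2+H(\det Du)\,dx,\qquad u:\Omega\subset\mathbb R^2\to\mathbb R^2,$$
where
$$H\in C^\infty(0,\infty)\text{ is convex},\qquad H(0+)=+\infty,\qquad H=+\infty\text{ on }(-\infty,0].\tag{H}$$
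An outer variation $u+t\varphi$ of a minimizer may have infinite energy. Whether minimizers in nonlinear elasticity are smooth, satisfy the Euler–Lagrange system, and have Jacobian bounded away from zero are Problems 3, 5 and 6 in Ball's list [2].

### Previous results

- Iwaniec, Kovalev and Onninen [11] proved Lipschitz regularity from the inner-variational equation. Their neo-Hookean type energies are conformally invariant, so that equation yields a holomorphic function. This structure is absent for $E$. Further regularity for conformally invariant energies is due to Guerra–Tione [9] and Martin–Yao [12].
- For $E$, under growth conditions on $H$, Bauman, Owen and Phillips [3] proved two maximum principles for *smooth* solutions. They deduced a priori estimates in terms of $L^p$ norms of $Du$ and $(Du)^{-1}$, with $p=p(H)$. In [4] they showed that $C^{1,\nu}$ equilibria are smooth, and they constructed a singular double covering equilibrium.
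- In the incompressible case, Evans and Gariepy [7] proved partial regularity of minimizers that are assumed Lipschitz and nondegenerate.
- For smooth, finite, strongly polyconvex integrands with bounded Hessian, minimizers are smooth off a closed null set [6]. Guerra and Tione [10] recently constructed a singular minimizer $\mathbb R^2\to\mathbb R^6$ in this class.

To my knowledge, neither local Lipschitz continuity nor the Euler–Lagrange system was known for minimizers of $E$, even for homeomorphic ones.

### New results

Let $\Omega$ be a bounded, simply connected Lipschitz domain, and let $u_0\in W^{1,2}$ have finite energy in a neighborhood of $\overline\Omega$. A *minimizer* is a minimizer of $E$ in $\mathcal A=u_0+W^{1,2}_0(\Omega,\mathbb R^2)$, extended by $u_0$. Minimizers exist, and finite-energy maps are continuous. Put
$$Y=\{y\notin u_0(\partial\Omega):\ \deg(u_0,\Omega,y)=1\}.$$

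**Theorem 1.** *Assume (H). Every minimizer $u$ is a $C^\infty$ diffeomorphism of $\Omega\cap u^{-1}(Y)$ onto $Y$. On this set $\det Du>0$ everywhere, and*
$$\operatorname{div}\big(Du+H'(\det Du)\operatorname{cof}Du\big)=0.\tag{1.1}$$

**Corollary 2.** *Assume (H).*

*(a) Let $u$ have locally finite energy in an open set and minimize $E$ under compactly supported variations. If $u$ is locally injective, then $u$ is $C^\infty$, $\det Du>0$ everywhere, and (1.1) holds.*

*(b) Let $u_0$ be injective on $\overline\Omega$, and put $\Omega^*=u_0(\Omega)$. For every minimizer $u$, the set $\Omega_0=\Omega\cap u^{-1}(\Omega^*)$ is a domain of full measure in $\Omega$, and $u:\Omega_0\to\Omega^*$ is a $C^\infty$ diffeomorphism. If $H(t)\ge e^{c/t}$ for some $c>0$ and all small $t$, then $\Omega_0=\Omega$.*

**Theorem 3 (incompressible case).** *Let $H(1)=0$ and $H=+\infty$ elsewhere, and let $u_0$ be injective on $\overline\Omega$. Then some minimizer is an area-preserving $C^\infty$ diffeomorphism of $\Omega$ onto $u_0(\Omega)$. It solves $\Delta u+\operatorname{cof}Du\,\nabla q=0$ with a smooth pressure $q$.*

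Corollary 2(a) answers the interior versions of Ball's three questions for injective minimizers of this model. I do not prove boundary regularity, or that *every* incompressible minimizer is smooth. In Corollary 2(b), for general $H$, I do not exclude that a null subset of $\Omega$ is squeezed into $\partial\Omega^*$.

The proof rests on a pointwise identity (§2). With a continuity argument in the integrand, it gives smooth minimizers of truncated energies (§3). A degree argument, inspired by [11] and by the Radó–Kneser–Choquet theorem, shows that these have no branch points (§4). The same identity then gives estimates independent of the truncation (§5).

### Standard facts

**(F1)** A planar $W^{1,2}$ map $w$ with $\det Dw>0$ a.e. is continuous, its components satisfy the weak maximum and minimum principles, and the area formula holds. For $U$ compactly contained in its domain, a.e. $y\notin w(\partial U)$ has exactly $\deg(w,U,y)$ preimages in $U$. See [8, Ch. 5].

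**(F2)** (Courant–Lebesgue.) Continuous maps with bounded Dirichlet energy whose components satisfy these principles obey $|w(x)-w(x')|^2\le C/\log(2+|x-x'|^{-1})$ on compact subsets.

**(F3)** Integrals of quasiconvex Carathéodory integrands that are bounded below and have at most quadratic growth are weakly lower semicontinuous in $W^{1,2}$ [1].

## 2. A pointwise identity

Identify $\mathbb R^2$ with $\mathbb C$, and 2-forms with functions. Write
$$F=Du,\quad P=u_z,\quad R=\overline{u_{\bar z}},\quad I=\tfrac12|F|^2=|P|^2+|R|^2,\quad J=\det F=|P|^2-|R|^2,$$
$$a=P_z,\qquad b=R_z,\qquad n=P_{\bar z}=\overline{R_{\bar z}}=\tfrac14\Delta u.$$
The 1-form $\omega_0=\operatorname{Im}(\bar P\,dP+\bar R\,dR)$ satisfies
$$d\omega_0=2(|a|^2+|b|^2-2|n|^2).$$
Where $P\ne0$, put $\mu=\bar R/P$, let $d\theta=\operatorname{Im}(dP/P)$ be the differential of the local rotation angle, and define
$$\mathcal Q=|a-\bar\mu n|^2+|b-\bar\mu\bar n|^2+2(1-|\mu|^2)_+|n|^2 .$$

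**Lemma 4.** *At a point where $J>0$, the following hold with an absolute constant $C$.*

*(a) For any map $u$,*
$$\frac JI|D^2u|^2\le C\mathcal Q,\qquad \Big|\sum_j\det\partial_jF\Big|\le C\sqrt{\mathcal Q}\,|D^2u|,$$
$$|\omega_0|\le C\sqrt{I\mathcal Q},\qquad |d\theta\wedge du|\le C\sqrt{\mathcal Q}.$$

*(b) Suppose that $\Delta u+\operatorname{cof}F\,\nabla q=e$ at the point. Suppose also that there either $dq=\kappa\,dJ$ with $\kappa\ge0$, or $dJ=0$. Then*
$$d\omega_0+J\,dq\wedge d\theta\ \ge\ 2\mathcal Q-C|e|\,|D^2u|.$$

*Proof.* The statements are invariant under rotations of the domain and of the target. So assume $P>R\ge0$ at the point, and hence $\mu\in[0,1)$. Put $\alpha=a-\mu n$ and $\beta=b-\mu\bar n$. Direct computation gives $2i\theta_z=(a-\bar n)/P$ and
$$\begin{aligned}
J_z/P&=a-\mu b+\bar n-\mu n=\alpha-\mu\beta+(1-\mu^2)\bar n,\\
\zeta:=2i\,\omega_0(\partial_z)/P&=a+\mu b-\bar n-\mu n=\alpha+\mu\beta-(1-\mu^2)\bar n.
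\end{aligned}\tag{2.1}$$
It also gives
$$|d\theta\wedge du|=|\mu\alpha+\bar\alpha-(1-\mu^2)n|,\qquad \sum_j\det\partial_jF=2(|a|^2-|b|^2).$$
Since $\big||a|-|b|\big|\le|\alpha|+|\beta|$ and $J/I\le1-\mu^2$, part (a) follows.

For (b), put $\xi=q_z$. The equation reads $2n=P(\mu\xi-\bar\xi)+e/2$. Hence
$$J\xi/P=-2(\bar n+\mu n)+O(|e|).\tag{2.2}$$
Now $dq\wedge d\theta=4\operatorname{Im}(\xi\theta_{\bar z})=\frac2P\operatorname{Re}[\xi(\bar a-n)]$. Up to errors $O(|e||D^2u|)$, we therefore have
$$\begin{aligned}
\tfrac12(d\omega_0+J\,dq\wedge d\theta)&=|a|^2+|b|^2-2|n|^2-2\operatorname{Re}[(n+\mu\bar n)(a-\bar n)]\\
&=\mathcal Q-2\operatorname{Re}(nJ_z)/P\\
&=\mathcal Q+\operatorname{Re}[(\bar\xi-\mu\xi)J_z].
\end{aligned}$$
The second line follows by expanding and using (2.1). The last term is nonnegative if $\xi=\kappa J_z$ or $J_z=0$. ∎

The maximum principles in the next lemma are due to Bauman, Owen and Phillips [3].

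**Lemma 5.** *Let $h$ be smooth and convex. Let $u$ be a smooth solution of $\Delta u+h''(J)\operatorname{cof}F\,\nabla J=0$ with $J>0$. Put $f=\int^J t\,h''(t)\,dt$ and $Z=I+f$. Then*
$$|\nabla Z|=2|\omega_0|,\qquad |df\wedge du|=J|\Delta u|\le C\sqrt{JI\mathcal Q},\qquad \Delta Z\ge-C\frac{|\Delta u|}{|F|}|\nabla Z|.$$
*Moreover, $J$ satisfies the strong minimum principle.*

*Proof.* Normalize as before, with $q=h'(J)$. By (2.2), $Z_z=P\zeta$. This says $\omega_0=\operatorname{Im}(Z_z\,dz)$, so $|\nabla Z|=2|\omega_0|$ and $\Delta Z=2\,d\omega_0$. Using (2.1), which gives $2\alpha=\zeta+J_z/P$, we find
$$\begin{aligned}
\tfrac14\Delta Z&=|\alpha|^2+|\beta|^2+2\operatorname{Re}[\alpha(\mu\bar n-n)]+2\operatorname{Re}(n\zeta)\\
&=|\alpha|^2+|\beta|^2+\tfrac12h''|J_z-\mu J_{\bar z}|^2+\operatorname{Re}[\zeta(n+\mu\bar n)].
\end{aligned}$$
This proves the inequality for $\Delta Z$. Next, $|df\wedge du|=|\operatorname{cof}F\,\nabla f|=J|\Delta u|$, which is estimated by Lemma 4(a).

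Finally, every map satisfies
$$\Delta J-\operatorname{div}\big((\operatorname{cof}F)^T\Delta u\big)=2\sum_j\det\partial_jF=4(|a|^2-|b|^2).\tag{2.3}$$
Here the left side equals $\operatorname{div}\big((\mathrm{Id}+h''(\operatorname{cof}F)^T\operatorname{cof}F)\nabla J\big)$. The right side is locally at most $C|\nabla J|$, because $|a|-|b|\le|a-\mu b|\le|J_z|/P+2|n|$. Hopf's maximum principle applies. ∎

## 3. Smooth minimizers of truncated energies

A *truncation* is a convex function $h\in C^\infty(\mathbb R)$ with $h''$ compactly supported in $(0,\infty)$. To select a prescribed minimizer later, we also allow a perturbation $V\in C_c^\infty(\mathbb R^2\times\{\det F>0\})$. Let $\mathcal K$ be the projection of its support onto the matrix variable.

**Proposition 6.** *For each $V$ there is $\varepsilon_V>0$ with the following property. For every truncation $h$ and every $\varepsilon\in[0,\varepsilon_V]$, the functional $\int_\Omega I+h(J)+\varepsilon V(x,Du)$ has a minimizer in $\mathcal A\cap C^\infty(\Omega)$.*

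*Proof.* **Step 1: modification at infinity.** Since $\int J$ is constant on $\mathcal A$, we may subtract an affine function and assume $h=0$ near $(-\infty,0]$. Fix $\Lambda$ with $h'\le\Lambda-1$, and put $f=Jh'(J)-h(J)$. Both $h(J)$ and $f$ lie in $[0,(\Lambda-1)J_+]$.

Let $\sigma\in(0,1)$ be small, to be fixed in Step 2. Choose a smooth convex $\phi$ with $\phi=0$ on $(-\infty,1]$, $\phi'=1$ near $+\infty$, and $s\phi''(s)\le\sigma$. For $L\ge1$ and $t\in[0,1]$, define
$$W_t(x,F)=I+t\Big[h(J)+L\phi\Big(\frac{\Lambda I-h(J)}L\Big)+\varepsilon V(x,F)\Big].$$
The function $(s,\tau)\mapsto\tau+L\phi((\Lambda s-\tau)/L)$ is convex and nondecreasing in both variables. Hence $W_t-\frac14|F|^2$ is polyconvex once $\varepsilon_V$ is small. For large $|F|$ we have $W_t=(1+t\Lambda)I+\text{const}$.

**Step 2: estimates for second derivatives.** Let $u\in C^1\cap W^{2,2}_{loc}$ solve $\operatorname{div}S=\mathbf g$, where $S=D_FW_t(x,Du)$ and $|\mathbf g|\le1$. We allow the $x$-argument of $V$ to be frozen. In this step $C$ is independent of $t,L,\sigma$, and $C_V$ depends only on $V$.

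Put $c=1+t\Lambda\phi'$ and $\gamma=t(1-\phi')$, so that $S=cF+\gamma h'\operatorname{cof}F+t\varepsilon V_F$. Since $\Lambda I-h\ge I$, we have $|F|(|\nabla c|+|\nabla\gamma|)\le C\sigma|D^2u|$. Therefore
$$\partial_jS=c\,\partial_jF+\gamma h''\,\partial_jJ\operatorname{cof}F+\gamma h'\operatorname{cof}\partial_jF+\mathcal R_j,\tag{3.1}$$
$$|\mathcal R_j|\le C\sigma|D^2u|+C_V\varepsilon\,\mathbf 1_{\{F\in\mathcal K\}}(1+|D^2u|).$$
In particular, $\Delta u+\frac\gamma c h''\operatorname{cof}F\,\nabla J=e$ with $|e|\le1+\sum_j|\mathcal R_j|$.

Let $\omega=\omega_0+\frac\gamma c f\,d\theta$. This form is defined everywhere, since $f=0$ near $\{J\le0\}$. We claim that
$$d\omega\ge\mathcal Q\,\mathbf 1_{\{J>0\}}-C\sigma|D^2u|^2-C|D^2u|.\tag{3.2}$$
Where $J\le0$, this follows from $d\omega\ge-4|n|^2$ and $4n=e$. Where $J>0$, apply Lemma 4(b). The extra term $f\,d(\gamma/c)\wedge d\theta$ is $O(\sigma|D^2u|^2)$, since $f\le\Lambda|P|^2$. On $\{F\in\mathcal K\}$ we have $|D^2u|^2\le C_V\mathcal Q$, so the quadratic error involving $\varepsilon$ is absorbed for a small $\varepsilon_V$ *independent of $h$*. This proves (3.2).

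Put $\mathcal E=1+|D^2u|^2+\gamma h''|\nabla J|^2$. By Lemma 4(a),
$$\Big|2\gamma h'\sum_j\det\partial_jF\Big|\le\tfrac18|D^2u|^2+C_1\mathcal Q\,\mathbf 1_{\{J>0\}},\qquad C_1=C_1(\Lambda).$$
Combining this with (3.1) and (3.2), and fixing $\sigma$ small, we obtain
$$\tfrac12\mathcal E\le\sum_j\partial_jS:\partial_jF+C_1\,d\omega+C.$$

Multiply by $\eta^2$, where $\eta\ge0$ is a cutoff, and integrate. Let $F_0$ be a constant matrix. For the first term, test the differentiated equation with $\eta^2(F-F_0)e_j$. For the second, write $\omega=\sum A_{ij}(F)\,dF_{ij}$. The $A_{ij}$ vanish at $0$ and are globally Lipschitz, uniformly in $t$ and $L$. Replace them by $A_{ij}(F)-A_{ij}(F_0)$, which does not change $d\omega$, and integrate by parts. Since $|DS|\le C(1+|F|)\sqrt{\mathcal E}$, we get
$$\int\eta^2\mathcal E\le C\int\eta^2+C\int\eta|\nabla\eta|\,|F-F_0|\,(1+|F|)\sqrt{\mathcal E}.\tag{3.3}$$
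When $F_0=0$, the factor $1+|F|$ can be dropped. Indeed, since $F^T\operatorname{cof}F=J\,\mathrm{Id}$, the $h''$ term of (3.1) then contributes $\gamma Jh''\,\nabla J\cdot\nabla\eta^2$, and $Jh''(J)$ is bounded. Thus
$$\int\eta^2\mathcal E\le C\int\big(\eta^2+|\nabla\eta|^2|F|^2\big).\tag{3.4}$$

**Step 3: all minimizers of $\int W_1$ are smooth.** Fix $L$ and $x_0\in\Omega$, and put $G_t=W_t(x_0,\cdot)$. We consider two kinds of maps $w$:

- local minimizers of $\int G_t(Dw)+g(x,w)$, with $g$ 1-Lipschitz in $w$, at an arbitrary point $y$;
- local minimizers of $\int W_1(x,Dw)$, at $y=x_0$, with $t=1$.

In both cases there is $\lambda$ such that, for small $r$ and all $\psi\in W_0^{1,2}(B_r(y))$,
$$\int_{B_r(y)}G_t(Dw)\le\int_{B_r(y)}G_t(Dw+D\psi)+\lambda r\int|D\psi|.\tag{3.5}$$

Let $X(r)$ be the mean of $|Dw-(Dw)_{B_r(y)}|^2$ over $B_r(y)$. We use two results of the partial regularity theory for strongly quasiconvex integrals; see [6], and [5] for almost minimizers.

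* **(E1)** For every affine map $\ell$, $X(r/2)\le Cr^{-4}\int_{B_r(y)}|w-\ell|^2+C\lambda^2r^2$.
* **(E2)** There is $\varepsilon_0>0$ such that $\liminf_{r\to0}X(r)<\varepsilon_0$ implies that $Dw$ is Hölder continuous near $y$.

Here $C$ and $\varepsilon_0$ are independent of $t$ and of the size of the mean gradient. The proofs use only the quasiconvexity constant, a bound for the Hessian of the integrand, and its modulus of continuity. In our case $D_F^2W_t$ and $D_F^3W_t$ are globally bounded. We also have:

* **(E3)** $\limsup_{r\to0}X(r)\le C_0$, with $C_0$ independent of $t$ and $w$.

To see this, note that $DG_t(F)-(1+t\Lambda)F$ is bounded. By the first variation of (3.5), when $\lambda r\le1$ the gradient of $w$ differs from that of its harmonic replacement in $B_r(y)$ by a bounded amount in mean square. Hence $X(\tau r)\le C\tau^2X(r)+C\tau^{-2}$. Iterating with a fixed small $\tau$ gives (E3).

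Let $T$ be the set of $t\in[0,1]$ for which all local minimizers of $\int G_t$ are $C^1$. Clearly $0\in T$.

*Claim. If $t_j\to t\in T$, there is no sequence $w_j$ of maps as above, with parameters $t_j$, such that each $w_j$ is singular at its point $y_j$.*

Suppose there is. By (E2) and (E3), we can choose $r_j$ such that $\lambda_jr_j\to0$, $X_j(r_j)\le2C_0$, and $X_j(r)\ge\varepsilon_0/2$ for all $r\le r_j$. Rescale $B_{r_j}(y_j)$ to $B_1$, preserving gradients. Write the rescaled maps as $A_jx+\text{const}+\tilde w_j$, where $A_j$ is the mean gradient and $\tilde w_j$ has mean zero. Along a subsequence, $\tilde w_j\rightharpoonup\tilde w$ in $W^{1,2}$, and one of two cases occurs.

If $A_j\to A$, then (F3) and the usual cutoff comparison show that $Ax+\tilde w$ is a local minimizer of $\int G_t$. If $|A_j|\to\infty$, the bounded, compactly supported function $DG_{t_j}(F)-(1+t_j\Lambda)F$ tends to zero in measure along $F=A_j+D\tilde w_j$. In that case $\tilde w$ is harmonic.

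In both cases $\tilde w\in C^1$. Applying (E1) at a small fixed radius contradicts $X_j\ge\varepsilon_0/2$. This proves the claim.

The claim shows that $T$ is open. Applied to constant sequences, it also shows that for $t\in T$ all the maps above are regular at $y$.

To see that $T$ is closed, let $t_j\in T$ converge to $t$, and let $w$ minimize $\int_BG_t$ on a disc $B$. Let $w_j$ minimize
$$\int_B G_{t_j}(Dv)+\sqrt{1+|v-w|^2}\qquad\text{over }v\in w+W^{1,2}_0(B).$$
By (F3) and the minimality of $w$, we have $w_j\rightharpoonup w$. Each $w_j$ is $C^1$, since $t_j\in T$. It solves a Legendre–Hadamard elliptic system with bounded right side, so it is in $W^{2,2}_{loc}$ by difference quotients. Now (3.4) gives $w\in W^{2,2}_{loc}$. By Poincaré's inequality in the plane, $X(r)\to0$ at every point. So $w\in C^1$ by (E2).

Thus $T=[0,1]$. Since $x_0$ was arbitrary, minimizers of $\int W_1(x,Du)$ have Hölder continuous gradients. They are smooth by Schauder theory.

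**Step 4: $L\to\infty$.** Let $u^L$ minimize $\int W_1$ in $\mathcal A$. These maps are bounded in $W^{1,2}$. By (3.4), $\int\mathcal E$ is locally bounded, uniformly in $L$.

Take concentric discs $B_r\subset B_s$ inside a fixed compact subset of $\Omega$, and put $M(s)=1+\sup_{B_s}|Du^L|$. For $x\in B_r$, let $e_j$ be the integral of $\mathcal E$ over $B_{2^{-j}(s-r)}(x)$, and put $a_j=e_j-e_{j+1}$. Inequality (3.3) and Poincaré's inequality on the annulus give
$$e_j\le CM(s)\,a_j.$$
Consequently $\sqrt{a_j}\le C\sqrt{M(s)}\,(\sqrt{e_j}-\sqrt{e_{j+1}})$. Summing the differences of the means of $Du^L$ over consecutive annuli yields
$$|Du^L(x)|\le\frac C{s-r}+C\sum_j\sqrt{a_j}\le\frac C{s-r}+C\sqrt{M(s)}.$$
Hence $M(r)\le\frac12M(s)+C/(s-r)$, and the standard iteration bounds $Du^L$ locally, uniformly in $L$. Then $e_j$ decays geometrically at a uniform rate. Morrey's lemma gives uniform local Hölder bounds for $Du^L$.

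Let $W^\infty=I+h(J)+\varepsilon V$. We have $W^\infty\le W_1\le W^\infty+\Lambda I$, and $W_1\to W^\infty$ pointwise. By (F3), a subsequential limit of $u^L$ minimizes $\int W^\infty$. Its gradient is locally Hölder continuous, so it is smooth. ∎

## 4. Approximation and absence of branch points

Under (H), subtract an affine function so that $H(1)=H'(1)=0$. Note that $\int_0^1H''=\int_0^1tH''\,dt=\infty$. Define truncations by
$$h_k(1)=h_k'(1)=0,\qquad h_k''=\chi_kH'',$$
where $0\le\chi_k\in C_c^\infty(0,\infty)$ increase to $1$ and equal $1$ on $[1/k,k]$. By extending the support of $\chi_k$ far enough towards $0$, we arrange that
$$m_k:=-\inf h_k'\to\infty,\qquad \sup h_k'\le Cm_k.\tag{4.1}$$

In the incompressible case take $V=0$ and $h_k=kh_1$, where $h_1$ is a truncation with $h_1(1)=h_1'(1)=0<h_1''(1)$. Then (4.1) holds too. In both cases $0\le h_k\uparrow H$ on $\mathbb R$.

**Lemma 7.** *Given $V$, there are $\varepsilon_k\to0$ and minimizers $u_k\in\mathcal A\cap C^\infty(\Omega)$ of $\int I+h_k(J)+\varepsilon_kV$ such that a subsequence converges strongly in $W^{1,2}$ to a minimizer $\hat u$ of $E$. Moreover,*
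$$\int_\Omega V(x,D\hat u)\le\int_\Omega V(x,Du)\qquad\text{for every minimizer }u\text{ of }E.\tag{4.2}$$

*Proof.* Put $E_k=\int I+h_k(J)$, $d_k=\min E_k$ and $d=\inf E$. Suppose $\limsup E_k(w_k)\le d$ and $w_k\rightharpoonup w$. Applying (F3) with a fixed $h_l$, and then letting $l\to\infty$, gives
$$\int\tfrac14|Dw|^2+H(\det Dw)\le\liminf\int\tfrac14|Dw_k|^2+h_k(\det Dw_k).$$
The remaining term $\int\frac14|Dw_k|^2$ is also lower semicontinuous. Hence $E(w)=d$, $E_k(w_k)\to d$ and $\|Dw_k\|_2\to\|Dw\|_2$. In particular, $d_k\uparrow d$.

Take $\varepsilon_k=\sqrt{d-d_k}+1/k$ and, for large $k$, take $u_k$ from Proposition 6. The preceding paragraph applies to $u_k$. Comparison with $u$ gives
$$d_k+\varepsilon_k\int V(x,Du_k)\le d+\varepsilon_k\int V(x,Du),$$
and (4.2) follows. ∎

We may assume $Du_k\to D\hat u$ a.e. Observe that **$u_k$ is harmonic near every point where $J\le0$.** At a local maximum of a nonzero linear function of $u_k$ we have $J=0$. So all such functions, and hence $|u_k|$, satisfy the maximum principle. By (F2), $u_k\to\hat u$ locally uniformly.

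Fix a point of $Y$ and translate it to $0$. By (F1) and (F2), the minimizers of $E$ are equicontinuous on $\overline\Omega$. So there are $\rho>0$ and a smooth, simply connected domain $U\Subset\Omega$ such that every minimizer satisfies $|u|>4\rho$ on $\overline\Omega\setminus U$. In particular, $\deg(\hat u,U,y)=1$ for $|y|\le4\rho$. For a map $w$, put
$$O_r(w)=\{x\in U:|w(x)|<r\}.$$

**Lemma 8.** *For large $k$, the map $u_k$ satisfies $|R|<2|P|$ on $O_\rho(u_k)$.*

*Proof.* Put $s=h_k'(J)+m_k\ge0$. The field $F+s\operatorname{cof}F+\varepsilon_kV_F$ is divergence free, so it equals $\operatorname{cof}Dv_k$ for a map $v_k$ on $\Omega$. Where $F\notin\mathcal K$,
$$(v_k)_z=(s+1)P,\qquad (v_k)_{\bar z}=(s-1)\bar R.$$
For $c\in\mathbb C$ with $|c|\le\frac12$, define
$$\Phi=m_k^{-1}\big(v_k+u_k-c\,\overline{(v_k-u_k)}\big).$$
Where $F\notin\mathcal K$, we have $m_k\Phi_z=2(P+cR)+s(P-cR)$ and $m_k\Phi_{\bar z}=s(\bar R-c\bar P)$. Therefore
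$$m_k^2\det D\Phi=4|P+cR|^2+4s(|P|^2-|c|^2|R|^2)+s^2(1-|c|^2)J.$$
Where $F\in\mathcal K$, we have $\det D\Phi=(1-|c|^2)J+o(1)$, uniformly as $k\to\infty$. Thus, for large $k$:

- where $J>0$, $\Phi$ is an orientation-preserving local diffeomorphism;
- near a point where $J\le0$, we have $s=0$, and $\Phi$ is holomorphic with derivative $2(P+cR)/m_k$.

In particular, the components of $\Phi$ satisfy the maximum and minimum principles.

By construction, $s/m_k$ is bounded and tends to $1$ a.e. After adding constants, $v_k/m_k\to\hat u$ in $W^{1,2}$. By (F2), $\Phi\to\hat u-c\,\overline{\hat u}$ uniformly on $\overline U$, and uniformly in $c$. The linear map $y\mapsto y-c\bar y$ preserves orientation and has uniformly bounded inverse. Hence, for large $k$,
$$\deg(\Phi,U,\Phi(x))=1\qquad\text{for all }x\in O_\rho(u_k),\ |c|\le\tfrac12 .$$

By the two alternatives above and the identity theorem, the interior of a fibre of $\Phi$ is closed in $\Omega$. It is therefore empty. Thus every point of a fibre is isolated and has positive index, so the index at $x$ is $1$.

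If $|R|\ge2|P|$ at $x$, then $J(x)\le0$ and we can choose $c$ with $P+cR=0$ at $x$. The index at $x$ is then at least $2$, a contradiction. ∎

Let $j_k$ be a median of $J_k=\det Du_k$ on $U$. The energy bound gives $|j_k|+h_k(j_k)\le C$. So, for large $k$, the $j_k$ lie in a compact subset of $(0,\infty)$ that is independent of $V$. In the incompressible case $j_k\to1$. Put
$$f_k=\int_{j_k}^{J_k}t\,h_k''(t)\,dt.$$

**Lemma 9.** *For large $k$, $\int_U|f_k|^{1/2}\le C$, with $C$ independent of $k$ and $V$.*

*Proof.* Multiplying the Euler–Lagrange system by $F^T$ gives the inner-variational equation $\nabla f_k=\operatorname{div}\mathbf T+\mathbf b$, where
$$\mathbf T=I\,\mathrm{Id}-F^TF+\varepsilon_k(V\,\mathrm{Id}-F^TV_F),\qquad \mathbf b=-\varepsilon_kV_x.$$
Both fields are bounded in $L^1$. Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\overline U$, and put
$$g=\Delta^{-1}\operatorname{div}\big(\operatorname{div}(\chi\mathbf T)+\chi\mathbf b\big).$$
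By the Calderón–Zygmund theorem, $g$ is bounded in weak $L^1(\Omega)$, hence in $L^{1/2}(\Omega)$.

The function $f_k-g$ is harmonic near $\overline U$. Its gradient is bounded in the sense of distributions, hence uniformly on $U$. So $f_k$ is bounded in $L^{1/2}(U)$ up to additive constants. These constants are bounded because $0$ is a median of $f_k$. ∎

## 5. The a priori estimate

In the next proposition, $P,I,\mathcal Q,\omega_0,\theta$ refer to the map $w$, and $f_-=\max(-f,0)$.

**Proposition 10.** *Let $w\in C(\overline U,\mathbb R^2)$ satisfy $|w|>\rho$ on $\partial U$, and let $|w|$ satisfy the weak maximum principle in $U$. Suppose that $w$ and a function $f$ are smooth on $O=O_\rho(w)$, with $P\ne0$ there. Put $Z=I+f$ and $\omega=\omega_0+f\,d\theta$. Assume that, for some $N\ge1$:*

*(i) $\int_O(I+|f|^{1/2})\le N$, and $|w(x)-w(x')|^2\le N/\log(2+|x-x'|^{-1})$ on $\overline U$.*

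*(ii) Almost everywhere in $O$,*
$$d\omega\ge\mathcal Q-N,\qquad |\omega\wedge dw|\le N(I+|f|)\sqrt{\mathcal Q},\qquad |\nabla Z|+|df_-\wedge dw|\le N\sqrt{I\mathcal Q}.$$

*(iii) For $\psi\in\{Z,f_-\}$ and every open $O'\Subset O$, $\ \sup_{O'}\psi\le\max(N,\max_{\partial O'}\psi)$.*

*Then*
$$\sup_{O_{\rho/2}(w)}(I+|f|)+\int_{O_{\rho/2}(w)}\mathcal Q\le C(N,\rho,U).$$

*Proof.* Write $O_r=O_r(w)$ and $M(r)=1+\sup_{O_r}(I+|f|)$. This is finite for $r<\rho$. Fix $\rho/2\le r<r'<\rho$ and put $\tau=(r'-r)/4$.

Let $\eta$ be a smooth function of $w$, with Lipschitz constant $C/\tau$, such that $\eta=1$ on $O_{r+2\tau}$ and $\eta=0$ off $O_{r+3\tau}$. By Stokes' theorem and (ii),
$$\int\eta^2\mathcal Q\le C+\frac C\tau\int\eta\,(I+|f|)\sqrt{\mathcal Q}.$$
By (i), $\int_{O_{r'}}(I+|f|)^2\le CM(r')^{3/2}$. Therefore
$$\int_{O_{r+2\tau}}\mathcal Q\le C\tau^{-2}M(r')^{3/2},\tag{5.1}$$
and, by (ii) and the Cauchy–Schwarz inequality,
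$$\Theta:=\int_{O_{r+2\tau}}\big(|\nabla Z|+|df_-\wedge dw|\big)\le C\tau^{-1}M(r')^{3/4}.$$

Let $x\in O_r$ and $\delta=\exp(-2N/\tau^2)$. By (i), $\overline{B_\delta(x)}\subset O_{r+\tau}$. We estimate $Z$ on circles in the domain, and $f_-$ on preimages of circles in the target.

*Estimate of $Z$.* Since $\int_O|Z|^{1/2}\le C$, Chebyshev's inequality gives a circle about $x$, of radius between $\delta/2$ and $\delta$, on which $\min|Z|\le C\delta^{-4}$ and $\oint|\nabla Z|\le C\Theta/\delta$. By (iii),
$$Z(x)\le N+C\delta^{-4}+C\Theta/\delta.$$

*Estimate of $f_-$.* By (i), $\int_O|f|^{1/4}|Dw|\le C$. By the coarea formula, $|w|$ has a regular value $\varrho\in(r+\tau,r+2\tau)$ such that
$$\int_{\partial O_\varrho}|\partial_sf_-|\,ds\le C\Theta/\tau,\qquad \int_{\partial O_\varrho}|f|^{1/4}\,ds\le C/\tau.$$
Let $O'$ be the component of $O_\varrho$ containing $x$. It has no holes, because $U$ is simply connected and $|w|$ satisfies the maximum principle. So $\partial O'$ is a single closed curve. Its length is at least $\delta$, since $O'\supset B_\delta(x)$. By (iii),
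$$f_-(x)\le N+C(\tau\delta)^{-4}+C\Theta/\tau.$$

Since $I+|f|=Z+2f_-$, these estimates give
$$\log M(r)\le C(r'-r)^{-2}+\tfrac34\log M(r').$$
Iterate along $r_j=\frac{7\rho}8-\frac\rho{8j}$, $j\ge1$. As $M(7\rho/8)<\infty$, we obtain
$$\log M(3\rho/4)\le C\sum_jj^4(3/4)^j<\infty.$$
The bound for $\int\mathcal Q$ now follows from (5.1). ∎

**Lemma 11.** *Let $u\in W^{2,2}\cap W^{1,\infty}$ satisfy $J\ge c>0$ and $\Delta u+\operatorname{cof}F\,\nabla q=0$. Suppose either that $q=H'(J)$ with $H$ as in (H), or that $J=1$ and $q\in W^{1,2}\cap L^\infty$. Then $u$ and $q$ are smooth.*

*Proof.* Put $f=JH'(J)-H(J)$ in the first case and $f=q$ in the second. By Lemma 4, the form $\omega=\omega_0+f\,d\theta$ satisfies $|D^2u|^2\le C\,d\omega$. Its coefficients are smooth functions of $(F,f)$, and $|\nabla f|\le C|D^2u|$.

Subtract the means of the coefficients and integrate by parts against a cutoff. The Sobolev–Poincaré inequality gives
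$$\int_{B_r}|D^2u|^2\le Cr^{-2}\Big(\int_{B_{2r}}|D^2u|\Big)^2.$$
By Gehring's lemma, $D^2u\in L^s_{loc}$ for some $s>2$. So $F$ is Hölder continuous. In the first case, Schauder theory concludes the proof.

In the second case, (2.3) gives
$$\operatorname{div}\big((\operatorname{cof}F)^T\operatorname{cof}F\,\nabla q\big)=2\sum_j\det\partial_jF.$$
If $D^2u\in L^s_{loc}$ with $2<s<4$, linear theory puts $\nabla q$, and then $D^2u$, in $L^{2s/(4-s)}_{loc}$. After finitely many steps we reach every finite exponent. Schauder estimates, applied alternately to $q$ and $u$, give smoothness. ∎

## 6. Proofs of the main results

**The approximations satisfy Proposition 10.** We check the hypotheses for $w=u_k$ and $f=f_k$, for large $k$. The constant $N$ may depend on $V$, but not on $k$. Lemma 8 gives $P\ne0$. Hypothesis (i) follows from (F2) and Lemma 9.

For (ii), there are three cases.

- If $J>0$ and $F\notin\mathcal K$, use Lemmas 4 and 5. Note that $J<j_k\le C$ wherever $f_k<0$.
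- If $J\le0$, then $n=0$, $df_k=0$ and $d\omega=2\mathcal Q=2(|a|^2+|b|^2)$. The bounds follow from $|R|<2|P|$.
- If $F\in\mathcal K$, then $h_k''(J)$, $f_k$ and $Z$ are bounded, and $|D^2u_k|^2\le C_V\mathcal Q$. Use Lemma 4 with $|e|\le C_V\varepsilon_k(1+|D^2u_k|)$.

For (iii), take $N$ larger than $|Z|+|f_k|$ on $\{F\in\mathcal K\}$. On $\{Z>N\}$ we have locally $\Delta Z\ge-C|\nabla Z|$. This follows from Lemma 5 where $J>0$, and from harmonicity where $J\le0$. Hence (iii) holds for $Z$.

Now consider $f_-$. If $J\le0$ somewhere on $\partial O'$, then $f_k$ takes its least possible value there, and there is nothing to prove. Otherwise $|R/P|<1$ on $\partial O'$. The function $R/P$ is holomorphic near every point where $|R/P|\ge1$, so the maximum modulus principle gives $J>0$ on $\overline{O'}$. Since $f_k$ is a nondecreasing function of $J$, the minimum principle of Lemma 5 on $\{f_k<-N\}$ gives (iii).

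We conclude that
$$\sup_{O_{\rho/2}(u_k)}\big(|Du_k|^2+|f_k|\big)+\int_{O_{\rho/2}(u_k)}\mathcal Q\le C(V).\tag{6.1}$$

**Proof of Theorem 1.** Since $\int_0^1tH''\,dt=\infty$, (6.1) bounds $J_k$ below by a positive constant. Lemma 4(a) then bounds $D^2u_k$ in $L^2$. Passing to the limit and using Lemma 11, we find that $\hat u$ is a smooth solution of (1.1), with $J>0$, on $O_{\rho/2}(\hat u)$.

Next we remove the dependence on $V$. Assume $j_k\to j$. Apply Proposition 10 to $\hat u$ itself, with $\rho/2$ in place of $\rho$ and $f=\int_j^JtH''\,dt$. Hypothesis (i) passes to the limit with a constant independent of $V$. Hypotheses (ii) and (iii) follow from Lemmas 4 and 5, since the equation for $\hat u$ does not contain $V$. Thus
$$\sup_{O_{\rho/4}(\hat u)}\Big(|D\hat u|+\frac1{\det D\hat u}\Big)+\int_{O_{\rho/4}(\hat u)}|D^2\hat u|^2\le C,\tag{6.2}$$
with $C$ **independent of $V$**.

Now let $u$ be any minimizer, and let $\delta>0$. Choose a smooth matrix field $F_0$ and a cutoff $\chi\in C_c^\infty(\mathbb R^2\times\{\det F>0\})$, with $0\le\chi\le1$, such that
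$$|Du-F_0|\le\delta\quad\text{and}\quad\chi(x,Du)=1$$
outside a subset of $\Omega$ of measure at most $\delta$. Let $\psi$ be a smooth function on matrices, with $0\le\psi\le1$, equal to $1$ on the ball of radius $\delta$ and supported in the ball of radius $2\delta$. Put
$$V(x,F)=-\chi(x,F)\,\psi(F-F_0(x)).$$
By (4.2), $V(x,D\hat u)\ne0$ outside a set of measure at most $\delta$. Hence $|D\hat u-Du|\le3\delta$ outside a set of measure at most $2\delta$.

As $\delta\to0$, the gradients of these minimizers $\hat u$ converge to $Du$ in measure. By equicontinuity, the maps converge uniformly to $u$. So (6.2) and (1.1) hold for $u$ on $O_{\rho/4}(u)$, and $u$ is smooth there by Lemma 11.

Every preimage of $0$ in $\Omega$ lies in this set and has positive Jacobian. Since the degree is $1$, there is exactly one preimage. The chosen point of $Y$ was arbitrary, so the theorem follows. ∎

**Proof of Corollary 2.** For (a), apply Theorem 1 with $u_0=u$ on a small disc on whose closure $u$ is injective.

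For (b), the degree is $1$ on $\Omega^*$ and $0$ off $\overline{\Omega^*}$. So $u:\Omega_0\to\Omega^*$ is a diffeomorphism, and $u(\Omega)\subset\overline{\Omega^*}$ by (F1). Moreover,
$$\int_\Omega J=\int_\Omega\det Du_0=|\Omega^*|=\int_{\Omega_0}J.$$
Hence $\Omega\setminus\Omega_0$ is null.

Assume now that $H(t)\ge e^{c/t}$ for small $t$. Suppose that some $x\in\Omega$ has $u(x)\in\partial\Omega^*$, say $u(x)=0$. Fix a disc $B\Subset\Omega$ centered at $x$. Every concentric circle in $B$ meets $u^{-1}(0)$. Otherwise, by (F1), the enclosed disc would have positive degree near $0$, and $u$ would take values outside $\overline{\Omega^*}$.

For small $s$, the circles with radii in a fixed interval also meet $\{|u|>2s\}$. Put
$$A_s=B\cap\{s<|u|<2s\},\qquad d_s=\int_{A_s}|Du|^2.$$
Integrating over these circles gives $\int_{A_s}|Du|\ge cs$, so $|A_s|\ge cs^2/d_s$. Since $\int_{A_s}J\le4\pi s^2$, the mean of $J$ on $A_s$ is at most $Cd_s$, which tends to $0$. Jensen's inequality gives
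$$C\ge\int_{A_s}H(J)\ge cs^2e^{c/d_s}.$$
Thus $d_s\ge c/\log(1/s)$. Summing over $s=2^{-j}$ contradicts $Du\in L^2$. ∎

**Proof of Theorem 3.** Take the minimizer $\hat u$ of Lemma 7, and fix any point of $Y=u_0(\Omega)$. Since $h_k=kh_1$ and $j_k\to1$, (6.1) shows that $J_k\to1$ uniformly on $O_{\rho/2}(u_k)$. By Lemma 4(a), $D^2u_k$ is bounded in $L^2$ there, and so is $\nabla f_k=-Du_k^T\Delta u_k$.

Pass to the limit in $J_k\Delta u_k+\operatorname{cof}Du_k\,\nabla f_k=0$ and apply Lemma 11. As before, $\hat u$ is a smooth diffeomorphism of $\Omega\cap\hat u^{-1}(Y)$ onto $Y$. The proof of Corollary 2(b) applies to this $H$ and shows that this set is all of $\Omega$. The field $-D\hat u^T\Delta\hat u$ is locally a gradient, so the pressure is globally defined on the simply connected domain $\Omega$. ∎

## 7. The inner-variational equation alone is not enough

In contrast with [11], finite-energy inner-stationary maps for $E$ need not be locally Lipschitz. Take $H(t)=-\log t$ and
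$$u(x)=(\varphi(x_1),\,|x_1|x_2),\qquad\text{where }\varphi'>0\text{ solves }\tfrac12\varphi'^2+\log(|x_1|\varphi')=0.$$
Then $\varphi'^2\sim2\log(1/|x_1|)$ as $x_1\to0$. So $u$ has locally finite energy, and its gradient is unbounded near $\{x_1=0\}$. With $W$ the integrand of $E$, the energy–momentum tensor is
$$F^TDW(F)-W\,\mathrm{Id}=\begin{pmatrix}\frac12(x_2^2-x_1^2)-1&x_1x_2\\ x_1x_2&\frac12(x_1^2-x_2^2)-\varphi'(x_1)^2-1\end{pmatrix},$$
which is divergence free in the sense of distributions.
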